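\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Stab}{\mathrm{Stab}}
\begin{document}
\begin{center}\Large\bf COARSE THRESHOLDS FOR\\ RANDOM SPARSE UNARY PREDICATES\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}
Fix a positive integer $n$ and $0<p<1$, and put $q=1-p$. Admit each point of $[n]=\{1,\ldots,n\}$ to a set $U$ independently with probability $p$. Following Shelah and Spencer \cite{SS94} we call the result the random unary predicate $U_{n,p}$. Throughout, $X,Y,Y'$ are independent copies of it. The letters $x,y,z$ denote fixed subsets of $[n]$, and $x_i\in\{0,1\}$ records whether $i\in x$. A {\em property} is any function $f$ from the subsets of $[n]$ to $\{0,1\}$. It is {\em increasing} if $x\subseteq y$ implies $f(x)\leq f(y)$. Three increasing properties to keep in mind are:
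\[ A:\ \exists_i\, U(i)\wedge U(i+1)\wedge U(i+2)\quad\mbox{(addition modulo $n$)} \]
\[ B:\ \mbox{$U$ meets each of $N$ given disjoint blocks of equal size} \]
\[ M:\ |U|\geq\sqrt n \]

Shelah and Spencer determined the functions $p(n)$ for which first order sentences about $U_{n,p}$ on a cycle obey the Zero-One Law. For small $p$ the law breaks down only at the powers $n^{-1/j}$, where patterns of $j$ points begin to appear. These thresholds are {\em coarse}. At $p=cn^{-1/3}$, for instance, the probability of $A$ tends to $1-e^{-c^3}$, whereas that of $M$ jumps from near zero to near one within $p\sim n^{-1/2}$. We now drop all assumptions on the language and on the built in relations. Is the appearance of a bounded pattern still the only way for a coarse threshold to arise?

Two definitions make the question precise. Call $i$ {\em pivotal} for $x$ if $f(x\cup\{i\})\neq f(x\setminus\{i\})$, and let $h_i(x)$ be the indicator of this. The {\em influence} of $f$ is
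\[ I=I_p(f)=p\sum_i\E\,h_i(X), \]
the expected number of pivotal points lying in $X$. For increasing $f$ the Margulis--Russo formula reads $I=p\frac{d}{dp}\Pr[f(X)=1]$. Hence a coarse threshold contains a value of $p$ at which $I$ is bounded. The {\em width} of an increasing property is the largest size of a minimal set having it. Apart from the property that always holds, the properties of width at most $w$ are those expressed by a sentence
\[ \exists_{i_1,\ldots,i_w}\,R(i_1,\ldots,i_w)\wedge U(i_1)\wedge\cdots\wedge U(i_w) \]
with $R$ an arbitrary built in relation.

Friedgut \cite{F99} conjectured in 1999 that an increasing property with $I\leq K$ agrees, outside an event of probability $\epsilon$, with an increasing property whose width is bounded in terms of $K$ and $\epsilon$ alone (see also \cite[\S 10.5]{OD}). For constant $p$ this follows from his junta theorem \cite{F98}, so the difficulty lies with sparse predicates. He proved the conjecture for graph properties, using their symmetry. Without symmetry, Bourgain's appendix to \cite{F99} finds bounded sets whose presence raises the probability of $f$, and Keevash, Lifshitz, Long and Minzer \cite{KLLM} obtained a quantitatively sharp result of that kind. Hatami \cite{H} showed that $f$ is close to a ``pseudo-junta'', a function that reads a small, input dependent set of points. His approximation need not be increasing, and it leaves the conjecture open. We prove the conjecture with the optimal bound, and we know of no earlier proof with any bound.

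\medskip
{\bf Theorem 1.} There is an absolute constant $C$ with the following property. For all $n$ and $p$, every increasing $f$ and every positive integer $k$, there is an increasing $g$ of width at most $C^k$ with
\[ \Pr[f(X)\neq g(X)]\leq\frac{I_p(f)}{k}. \]

Thus Friedgut's conjecture holds with width $C^{\lceil K/\epsilon\rceil}$. The theorem also applies to rare properties. If $f$ has probability $\mu$, however small, and $I\leq K\mu$, then the same width gives error at most $\epsilon\mu$.

The converse direction takes one line. If $g$ has width $w$ then $I_p(g)\leq w$, because a pivotal point of $x$ that lies in $x$ belongs to every minimal set inside $x$.

Example $B$ shows that exponential width is needed for every $p\leq 1/2$. (For $p=1/2$ compare O'Donnell and Wimmer \cite{OW}.) Let $k\geq 64$. Take the block size $s$ maximal with $\pi=q^s>e^{-k/32}$, so that $\pi\leq 2e^{-k/32}<1/2$, and take $N=\lfloor 1/\pi\rfloor$. Then
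\[ I\leq pNsq^{s-1}\leq 2sp\leq 2\ln(1/\pi)<k/16. \]
With probability at least $1/4$ no block is missed, and with probability at least $1/8$ exactly one is. Let $g$ be increasing of width at most $N/2$, and let $\gamma$ be its probability given $B$. Sample a set conditioned on $B$ and empty a uniformly chosen block. The result is a set conditioned to miss exactly one block, and it has $g$ with probability at least $\gamma/2$. So $g$ errs with probability at least $(1-\gamma)/4+\gamma/16\geq 1/16>I/k$. The width in Theorem 1 must therefore exceed $N/2\geq e^{k/32}/8$.

\bigskip
{\em Remark.} The property $g$ of Theorem 1 need not share the symmetries of $f$. In \S 4 we show that all symmetries can be kept, at width $C^{k^2}$. In \S 5 we turn to the random graph $G(n,n^{-\alpha})$, whose first order Zero-One Law at irrational $\alpha$ is due to Shelah and Spencer \cite{SS88}. We show that for almost every $\alpha$ the least influence of a graph property with probability bounded away from zero and one is $(\ln n)^{1/2+o(1)}$.

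\bigskip
The case $p>1/2$ of Theorem 1 reduces to the case $p\leq 1/2$. Write $q=(1-p')^t$ with $t$ an integer and $p'\leq 1/2$. Replace each point $i$ by a block of $t$ points, and let $f'$ apply $f$ to the set of blocks that are met. Since $tp'(1-p')^{t-1}\leq p$, we have $I_{p'}(f')\leq I_p(f)$. Let $g'$ approximate $f'$. Independently for each $i$, let $A_i$ be a $p'$-random subset of block $i$ conditioned to be nonempty, and put $g(x)=g'(\bigcup_{i\in x}A_i)$. This $g$ is increasing and no wider than $g'$, and its expected error is the error of $g'$. From now on we assume $p\leq 1/2$.

\section{The Sparse Case.}
The proof has two steps. We first approximate $f$ by a function that reads few points but may fail to be increasing. We then make that function increasing by means of a game, with no increase in the error.

Given a family $\cS$ of nonempty sets, define the {\em core} $J(x)$ to be the union of the members of $\cS$ contained in $x$. The core is increasing in $x$, and
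\begin{equation}\label{core}
J(x)\subseteq x'\subseteq x\quad\Longrightarrow\quad J(x')=J(x).
\end{equation}
Define the {\em splice} of $x$ and $y$, with respect to the family, by
\[ x*y=\bigl(x\cap J(x\cup y)\bigr)\cup\bigl(y\setminus J(x\cup y)\bigr). \]
It copies $x$ on the core of $x\cup y$ and copies $y$ elsewhere. Put $\ell=6k$. The following lemma is proved in \S 3.

\medskip
{\bf Lemma 1.} Let $f$ be any property, increasing or not. There is a family $\cS$ of nonempty sets of size at most $\ell$, preserved by every permutation of $[n]$ that preserves $f$, such that
\begin{equation}\label{mass}
\sum_{S\in\cS}p^{|S|}\leq 2^{125k}I.
\end{equation}
Moreover, with respect to $\cS$ or any larger family, $X*Y$ has the distribution of $X$ and
\begin{equation}\label{splice}
\Pr[f(X*Y)\neq f(X)]\leq 4I/k.
\end{equation}

Let $\varphi_y(x)=f(x*y)$, the splice being taken with respect to $\cS$. Even for increasing $f$ this need not be increasing in $x$. A new point of $x$ can enlarge the core, and that can push points of $y$ out of the splice.

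To repair this, let $\varphi$ be any property and let $x,y$ be sets. Two players, Adder and Remover, both knowing $x$ and $y$, modify a set that starts as $y$. There are $n$ rounds, and in round $i$:
\begin{itemize}
\item if $i\in x\setminus y$, Adder decides whether to add $i$;
\item if $i\in y\setminus x$, Remover decides whether to remove $i$;
\item otherwise nothing happens.
\end{itemize}
Adder wins if the final set $z$ has $\varphi(z)=1$. Put $G_\varphi(x,y)=1$ if Adder has a winning strategy and $G_\varphi(x,y)=0$ otherwise.

\medskip
{\bf Lemma 2.} For all properties $\varphi,\varphi'$:
\begin{itemize}
\item[(a)] $G_\varphi(x,y)$ is increasing in $x$.
\item[(b)] If $\varphi$ is increasing then $G_\varphi(x,y)=\varphi(x)$.
\item[(c)] If, for $z\subseteq x\cup y$, the value $\varphi(z)$ depends only on $z\cap T$, then $G_\varphi(x,y)=G_\varphi(x\cap T,y)$.
\item[(d)] $\Pr[G_\varphi(X,Y)\neq G_{\varphi'}(X,Y)]\leq\Pr[\varphi(X)\neq\varphi'(X)]$.
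\end{itemize}

{\em Proof.} A new point of $x$ either gives Adder an option or takes an option from Remover. This is (a). If $\varphi$ is increasing, it is optimal for Adder always to add and for Remover always to remove. The final set is then $x$, which is (b). In (c) both games end in a subset of $x\cup y$. So only the rounds in $T$ affect the winner, and in those rounds the two games have the same rules.

For (d) let $V_i$ be the value of the game for $\varphi$ after round $i$. We regard it as a function of arbitrary bits $z_1,\ldots,z_i$ and of the pairs $(x_j,y_j)$ with $j>i$. Thus $V_n=\varphi$ and $V_0=G_\varphi$. Define $V_i'$ from $\varphi'$ in the same way. Let $\epsilon_i$ be the expectation of $|V_i-V_i'|$ when all these bits are independent and equal to one with probability $p$. It suffices to show $\epsilon_{i-1}\leq\epsilon_i$.

Fix the bits whose index is not $i$. Let $a_0,a_1$ be the values of $V_i$ at $z_i=0,1$, and let $a_0',a_1'$ be those of $V_i'$. Then $V_{i-1}$ equals
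\[ a_0,\qquad a_1,\qquad \max(a_0,a_1),\qquad \min(a_0,a_1) \]
according as $(x_i,y_i)$ is $(0,0)$, $(1,1)$, $(1,0)$ or $(0,1)$. The last two cases have the same probability $pq$. Sorting two pairs of numbers does not increase their distance:
\begin{multline*}
|\max(a_0,a_1)-\max(a_0',a_1')|+|\min(a_0,a_1)-\min(a_0',a_1')|\\
\leq|a_0-a_0'|+|a_1-a_1'|.
\end{multline*}
So the average of $|V_{i-1}-V_{i-1}'|$ over $(x_i,y_i)$ is at most
\[ (q^2+pq)|a_0-a_0'|+(p^2+pq)|a_1-a_1'|=q|a_0-a_0'|+p|a_1-a_1'|. \]
This is the average of $|V_i-V_i'|$ over $z_i$. $\Box$

\bigskip
{\em Remark.} If $x\cup y$ and $x\cap y$ are held fixed, $G_\varphi$ is the result of sorting $\varphi$ along each coordinate of a cube in turn. That is the classical shifting operation, used for testing monotonicity by Goldreich, Goldwasser, Lehman, Ron and Samorodnitsky \cite{GGLRS}. What we need is that the value is also increasing in $x$ when $y$ is held fixed, although the cube then changes with $x$.

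\bigskip
We can now prove Theorem 1. Let $f$ be increasing and set
\[ g_{y,y'}(x)=G_{\varphi_y}(x,y'). \]
By (a) this is increasing in $x$. Apply (d) to $\varphi_y$ and $f$, use (b) for $f$, and average over $y$. By (\ref{splice}),
\begin{equation}\label{err}
\Pr[g_{Y,Y'}(X)\neq f(X)]\leq 4I/k.
\end{equation}
We claim that
\begin{equation}\label{local}
g_{y,y'}(x)=g_{y,y'}\bigl(x\cap J(x\cup y\cup y')\bigr).
\end{equation}
Put $T=J(x\cup y\cup y')$ and let $z\subseteq x\cup y'$. As $J(z\cup y)\subseteq T$, we have
\[ J(z\cup y)\subseteq(z\cap T)\cup y\subseteq z\cup y. \]
By (\ref{core}) the sets $(z\cap T)\cup y$ and $z\cup y$ have the same core, and $z\cap T$ agrees with $z$ on that core. Hence $(z\cap T)*y=z*y$. So $\varphi_y(z)$ depends only on $z\cap T$, and (c) gives (\ref{local}).

Put $w=k\ell\,3^\ell2^{125k}$, and truncate $g_{y,y'}$ by discarding its minimal sets of size greater than $w$. By (\ref{local}) this changes the value at $x$ only if $|J(x\cup y\cup y')|>w$. By (\ref{mass}),
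\[ \E\,|J(X\cup Y\cup Y')|\leq\sum_{S\in\cS}|S|(3p)^{|S|}\leq\ell\,3^\ell2^{125k}I, \]
so by Markov's inequality the change has probability at most $I/k$. For some $y,y'$ the truncated property therefore differs from $f$ with probability at most $5I/k$. It is increasing and has width at most $w=2^{O(k)}$. Replacing $k$ by $5k$ gives Theorem 1.

\section{Background.}
This section proves Lemma 1. The one outside result used is Bonami's inequality \cite[\S 9.1]{OD}: a multilinear polynomial $Q$ of degree at most $r$ in independent uniform signs satisfies $\E\,Q^4\leq 9^r(\E\,Q^2)^2$.

\subsection{The Expansion.}
Every real function $h$ on the subsets of $[n]$ has a unique expansion
\[ h(x)=\sum_Sb_S\prod_{j\in S}(x_j-p). \]
The products are orthogonal, so $\E\,h(X)^2=\sum_Sb_S^2(pq)^{|S|}$. Taking expectations term by term,
\begin{equation}\label{plant}
\E\,h(X\cup T)=\sum_{S\subseteq T}b_Sq^{|S|}.
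\end{equation}
The iterated difference in the coordinates of $T$ is
\begin{equation}\label{diff}
\sum_{R\subseteq T}(-1)^{|T\setminus R|}h\bigl((x\setminus T)\cup R\bigr)=\sum_{S\supseteq T}b_S\prod_{j\in S\setminus T}(x_j-p).
\end{equation}
Let $\tilde X$ be obtained from $X$ by replacing each $X_j$ by $Y_j$ independently with probability $1/4$. We write
\[ \Stab(h)=\E\,h(X)h(\tilde X)=\sum_S(3/4)^{|S|}b_S^2(pq)^{|S|}. \]

\subsection{Global Events.}
An event that stays rare whenever a few points are planted is unlikely to survive resampling. The next lemma is a form of the small set expansion theorem of \cite{KLLM}. We include a proof, by the symmetrization method of Bourgain's appendix to \cite{F99}.

\medskip
{\bf Lemma 3.} Let $h$ be a property with $\E\,h(X\cup T)\leq\theta$ whenever $|T|\leq r$. Then
\[ \Stab(h)\leq\left((3/4)^r+(576^r\theta)^{1/3}\right)\E\,h(X). \]

{\em Proof.} Let $|T|\leq r$. For $R\subseteq T$ the set $X$ misses $T\setminus R$ with probability at least $2^{-r}$, so $\E\,h((X\setminus T)\cup R)\leq 2^r\theta$. Square (\ref{diff}), apply Cauchy--Schwarz on the left and take expectations. This gives
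\begin{equation}\label{gen}
\sum_{S\supseteq T}b_S^2(pq)^{|S\setminus T|}\leq 8^r\theta.
\end{equation}
Let $P$ be the part of the expansion of $h$ with $|S|\leq r$, and let $V=\E\,P(X)^2$. In the rest of the proof $S,S'$ range over sets of size at most $r$. The value $P(X)$ is the average over $Y$ of $\sum_Sb_S\prod_{j\in S}(X_j-Y_j)$. Each $X_j-Y_j$ is nonzero with probability $2pq$, and the nonzero ones are independent uniform signs. By the inequalities of Jensen and Bonami,
\[ \E\,P(X)^4\leq 9^r\sum_{S,S'}b_S^2b_{S'}^2(2pq)^{|S\cup S'|}
\leq 36^r\sum_Sb_S^2(pq)^{|S|}\sum_{S'}b_{S'}^2(pq)^{|S'\setminus S|}. \]
Split the inner sum according to $T=S\cap S'$. By (\ref{gen}) it is at most $2^r8^r\theta$, and so $\E\,P(X)^4\leq 576^r\theta V$. H\"older's inequality now gives
\[ V=\E\,P(X)h(X)\leq(576^r\theta V)^{1/4}(\E\,h(X))^{3/4}, \]
that is, $V\leq(576^r\theta)^{1/3}\E\,h(X)$. The sets of size greater than $r$ contribute at most $(3/4)^r\E\,h(X)$ to $\Stab(h)$. $\Box$

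\subsection{The Family.}
As in Hatami \cite{H}, the family is read off from large coefficients. Put $r=5k$ and $\tau=2^{-12r}$. Let $b^i_S$ be the coefficients of the pivotal indicator $h_i$. They vanish when $i\in S$. Set
\[ \cS=\{S\cup\{i\}:\ i\in[n],\ |S|\leq r,\ |b^i_S|\geq\tau\}. \]
These sets are nonempty and of size at most $r+1\leq\ell$, and the definition respects the symmetries of $f$. Since $p\leq 2pq$,
\[ \sum_{S\in\cS}p^{|S|}\leq\sum_ip\,\frac{2^r}{\tau^2}\sum_S(b^i_S)^2(pq)^{|S|}=\frac{2^r}{\tau^2}\,I=2^{125k}I, \]
which is (\ref{mass}).

Let $J$ be the core for $\cS$. Put $h_i^*(x)=h_i(x)$ if $i\notin J(x\cup\{i\})$ and $h_i^*(x)=0$ otherwise. Like $h_i$, this does not depend on $x_i$. Let $|T|\leq r$. If $i\in J(T\cup\{i\})$ then $h_i^*(X\cup T)$ is always zero. Otherwise $|b^i_S|<\tau$ for all $S\subseteq T$, and (\ref{plant}) gives $\E\,h_i^*(X\cup T)\leq\E\,h_i(X\cup T)\leq 2^r\tau$. So Lemma 3 applies to $h_i^*$ with $\theta=2^{-11r}$. Since $576/2^{11}<(3/4)^3$ and $(3/4)^5<1/4$, we get
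\begin{equation}\label{stab}
\Stab(h_i^*)\leq 2\cdot 4^{-k}\,\E\,h_i(X).
\end{equation}

\subsection{The Splice.}
Take the splice with respect to a family containing $\cS$, and write $H$ for the core of that family. Condition on $\Omega=X\cup Y$ and on the symmetric difference $\Delta$ of $X$ and $Y$. What remains random are the independent uniform signs $\sigma_j=X_j-Y_j$ for $j\in\Delta$. The splice $X*Y$ is obtained from $X$ by reversing the signs on the fixed set $D=\Delta\setminus H(\Omega)$. Hence it has the distribution of $X$.

Under this conditioning write $f(X)=\sum_{T\subseteq\Delta}c_T\sigma_T$, where $\sigma_T=\prod_{j\in T}\sigma_j$. As $f$ takes the values zero and one,
\begin{equation}\label{flip}
\Pr[f(X*Y)\neq f(X)\mid\Omega,\Delta]\leq\sum_{T\cap D\neq\emptyset}4c_T^2.
\end{equation}
For $i\in\Delta$ put
\[ d_i(X)=f(X\cup\{i\})-f(X\setminus\{i\})=\sum_{T\ni i}2c_T\sigma_{T\setminus\{i\}}, \]
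so that $|d_i|=h_i$. Then $\sum_T4|T|c_T^2=\sum_{i\in\Delta}\E[h_i(X)\mid\Omega,\Delta]$. The event $i\in\Delta$ has probability $2pq$ and is independent of $h_i(X)$, so this sum has expectation at most $2I$. The sets with $|T|>k$ therefore contribute at most $2I/k$ to the expectation of the right side of (\ref{flip}).

For the smaller sets we use $\tilde X$. Under the conditioning it arises from $X$ by reversing each sign with probability $1/4$, so
\[ \E[d_i(X)d_i(\tilde X)\mid\Omega,\Delta]=\sum_{T\ni i}4c_T^2\,2^{1-|T|}. \]
Let $i\in D$. Then $i\notin J(\Omega)$, while $X\cup\{i\}$ and $\tilde X\cup\{i\}$ are subsets of $\Omega$. So $|d_i|=h_i^*$ at both $X$ and $\tilde X$, and
\[ \sum_{T\ni i,\ |T|\leq k}4c_T^2\leq 2^k\,\E[h_i^*(X)h_i^*(\tilde X)\mid\Omega,\Delta]. \]
Sum over $i\in D$, extend the sum on the right to $i\in\Delta$, and take expectations. By (\ref{stab}) the sets with $|T|\leq k$ contribute at most
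\[ 2^k\sum_i2pq\,\Stab(h_i^*)\leq 4\cdot 2^{-k}I\leq 2I/k. \]
This proves (\ref{splice}) and completes the proof of Lemma 1.

\section{The Symmetric Model.}
The property found in \S 2 depends on the sets $y,y'$ and on the order of the rounds, and these choices may destroy the symmetry of $f$. For a rotation invariant property on the cycle, as in \cite{SS94}, one would like the approximation to say that $U$ contains a rotated copy of some bounded pattern from a list. This can be arranged for any group.

\medskip
{\bf Theorem 2.} There is an absolute constant $C$ with the following property. For all $n$ and $p\leq 1/2$, every increasing $f$ and every positive integer $k$, there is an increasing $g$ of width at most $C^{k^2}$, preserved by every permutation of $[n]$ that preserves $f$, with
\[ \Pr[f(X)\neq g(X)]\leq\frac{I_p(f)}{k}. \]

For graph properties this is Friedgut's theorem \cite{F99}, with an explicit bound. We do not know whether $k^2$ can be replaced by $k$.

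Keep $\cS$, $J$ and $\ell$ from \S 2. Lemma 2 holds whatever the order of the rounds. Let $u(x)$ be the average of $g_{Y,Y'}(x)$ over $Y$, $Y'$ and a uniformly random order. Then $u$ has all the symmetries of $f$, and by (\ref{err})
\begin{equation}\label{u}
\E\,|u(X)-f(X)|\leq 4I/k.
\end{equation}
Averaging has spread the dependence of $u$ over many points, and we must gather it again. For any set $T$ put
\[ W(T)=\sum_{S\in\cS,\ S\supseteq T}p^{|S\setminus T|}. \]
By (\ref{mass}), $W(\emptyset)\leq 2^{125k}I$. By the binomial theorem, for every set $R$,
\begin{equation}\label{binom}
\sum_{T\supseteq R}W(T)(2p)^{|T\setminus R|}=\sum_{S\in\cS,\ S\supseteq R}(3p)^{|S\setminus R|}\leq 3^\ell W(R).
\end{equation}
We claim that for any two sets $a,b$,
\begin{equation}\label{lip}
u(a)-u(b)\leq 2^\ell\sum_{T\subseteq a,\ T\not\subseteq b}W(T).
\end{equation}
Indeed, by (\ref{local}) and monotonicity, $g_{Y,Y'}(a)\leq g_{Y,Y'}(b)$ unless $a\cap J(a\cup Y\cup Y')\not\subseteq b$. In that event there is an $S\in\cS$ for which $T=S\cap a$ is not contained in $b$ and $S\setminus T\subseteq Y\cup Y'$. A union bound gives (\ref{lip}).

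Put $\delta=(k\,54^\ell2^{125k})^{-1}$. Call a nonempty set $T$ {\em heavy} if $W(T)\geq\delta^{\ell-|T|}$ and {\em light} otherwise. Heavy sets have size at most $\ell$, and every member of $\cS$ is heavy. Let $H$ be the core for the family of heavy sets. For the rest of this section the splice is taken with respect to that family.

For a set $\Omega$ let $L(\Omega)$ be the sum of $W(T)$ over all pairs $(T,S)$ of subsets of $\Omega$ such that $S$ is heavy and $T\cap S$ is light. Grouping the pairs by $R=T\cap S$,
\[ \E\,L(X\cup Y)\leq\sum_{R\ \rm light}(2p)^{|R|}
\Bigl[\sum_{T\supseteq R}W(T)(2p)^{|T\setminus R|}\Bigr]
\Bigl[\sum_{S\supseteq R,\ S\ \rm heavy}(2p)^{|S\setminus R|}\Bigr]. \]
By (\ref{binom}) the first bracket is at most $3^\ell W(R)$. A heavy $S$ containing a light $R$ is strictly larger than $R$, so $W(S)\geq\delta^{\ell-|R|-1}$. Hence the second bracket is at most $\delta^{-(\ell-|R|-1)}3^\ell W(R)\leq 3^\ell\delta$. Using (\ref{binom}) once more, for the empty set,
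\begin{equation}\label{L}
2^\ell\,\E\,L(X\cup Y)\leq 54^\ell\,\delta\,W(\emptyset)\leq I/k.
\end{equation}

Call $x'$ {\em closed} if $H(x')=x'$. The set $H(x)$ is closed and contains every closed subset of $x$. Define
\[ a(x',y)=x'\cup\bigl(y\setminus H(x'\cup y)\bigr),\qquad
\Psi(x)=\max_{x'\subseteq x,\ x'\ \rm closed}\E\,u\bigl(a(x',Y)\bigr). \]
The function $\Psi$ is increasing, has the symmetries of $f$, and satisfies $\Psi(x)=\Psi(H(x))$.

\medskip
{\em Claim.} For every $x$, $\ |\Psi(x)-\E\,u(x*Y)|\leq 2^\ell\,\E\,L(x\cup Y)$.

\medskip
Suppose the Claim is known. Since $X*Y$ has the distribution of $X$, we may combine (\ref{L}), (\ref{u}) and (\ref{splice}) to get
\[ \E\,|\Psi(X)-f(X)|\leq I/k+4I/k+4I/k. \]
So the property $\Psi\geq 1/2$ differs from $f$ with probability at most $18I/k$. Discard its minimal sets of size greater than $w=k\ell\,\delta^{-\ell}3^\ell2^{125k}$. This keeps the symmetries, and it changes the value at $x$ only if $|H(x)|>w$. By (\ref{binom}),
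\[ \E\,|H(X)|\leq\ell\,\delta^{-\ell}\sum_TW(T)p^{|T|}\leq\ell\,\delta^{-\ell}3^\ell2^{125k}I, \]
so the change has probability at most $I/k$. As $w=2^{O(k^2)}$, replacing $k$ by $19k$ gives Theorem 2.

It remains to prove the Claim. Fix $y$, and put $\Omega=x\cup y$ and $z=x*y$.

Let $x'\subseteq x$ be closed and let $a=a(x',y)$. Suppose $T\subseteq a$ and $i\in T\setminus z$. Since $x'\subseteq x\cap H(\Omega)\subseteq z$, we have $i\in y\setminus H(x'\cup y)$. Since $i\in y\setminus z$, we have $i\in H(\Omega)$, so $i$ lies in a heavy $S\subseteq\Omega$. The set $T\cap S$ lies in $x'\cup y$ and contains the point $i\notin H(x'\cup y)$, so it is light. Thus $(T,S)$ is counted in $L(\Omega)$, and (\ref{lip}) gives
\[ u(a)\leq u(z)+2^\ell L(\Omega). \]

Now take $x'=H(x)$ in particular. Suppose $T\subseteq z$ and $i\in T\setminus a$. Since $y\setminus H(\Omega)\subseteq a$, we have $i\in x\cap H(\Omega)$. Since $H(x)\subseteq a$, we have $i\notin H(x)$. Again $i$ lies in a heavy $S\subseteq\Omega$. This time $T\cap S\subseteq z\cap H(\Omega)\subseteq x$. As $T\cap S$ contains the point $i\notin H(x)$, it is light. So (\ref{lip}) gives
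\[ u(z)\leq u(a)+2^\ell L(\Omega). \]
Averaging the two inequalities over $y$ proves the Claim.

\section{The Graph Model.}
The random graph $G(n,p)$ is a random unary predicate on the pairs from $[n]$. A {\em graph property} is a property preserved by relabelling the vertices. Friedgut \cite{F99} showed that an increasing graph property cannot have a coarse threshold at $n^{-\alpha}$ with $\alpha$ irrational. We find the exponent of $\ln n$ in the width of the widest possible threshold.

Say that $\alpha$ has {\em irrationality exponent two} if for every $\eta>0$ there is a $c>0$ with $|v-\alpha m|\geq cm^{-1-\eta}$ for all integers $v$ and $m\geq 1$. Almost every real has this property and, by Roth's theorem, so does every algebraic irrational.

\medskip
{\bf Theorem 3.} Let $\alpha\in(0,1)$ have irrationality exponent two, let $p=n^{-\alpha}$, and fix $0<\epsilon<1/2$. Among graph properties whose probability in $G(n,p)$ lies in $[\epsilon,1-\epsilon]$, the least influence is
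\[ (\ln n)^{1/2+o(1)}. \]
The same holds among increasing graph properties.

\medskip
In particular, a graph property of influence at most $(\ln n)^{0.49}$ has probability within $o(1)$ of zero or one, whatever language it is written in. The lower bound is proved uniformly for $p$ within a factor two of $n^{-\alpha}$. Hence an increasing graph property of probability $1/2$ at $n^{-\alpha}$ rises from $\epsilon$ to $1-\epsilon$ within
\[ p=n^{-\alpha}\left(1\pm(\ln n)^{-1/2+o(1)}\right). \]
The bound $O((\ln n)^{-2})$ on the absolute width of a threshold, conjectured by Friedgut and Kalai \cite{FK} and recently established in \cite{OAI}, gives no information at this scale.

\medskip
We begin with the lower bound. Let $f$ have probability in $[\epsilon,1-\epsilon]$ and apply Lemma 1 with $k=\lceil 8I/\epsilon\rceil$. We have $\Pr[f(X)\neq f(Y)]\geq\epsilon$, and $X*Y=Y$ whenever $J(X\cup Y)$ is empty. By (\ref{splice}) this core is nonempty with probability at least $\epsilon/2$. Therefore
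\[ \epsilon\,2^{-\ell-1}\leq\sum_{S\in\cS}p^{|S|}\leq 2^{125k}k. \]
The family $\cS$ is a union of at most $(2\ell)^{2\ell}$ isomorphism classes of graphs. A class of graphs with $v\leq 2\ell$ nonisolated vertices has between $(n/v)^v$ and $n^v$ members. So for some $v$ and some number of edges $m$ with $1\leq m\leq 6k$,
\[ |\ln(n^vp^m)|=O_\epsilon(k\ln 2k). \]
For $p$ within a factor two of $n^{-\alpha}$ this yields $|v-\alpha m|\ln n=O_\epsilon(k\ln 2k)$. By the hypothesis on $\alpha$, $\ln n=O(k^{2+\eta})$ for every $\eta>0$. Thus $I\geq(\ln n)^{1/2-o(1)}$.

For the upper bound we use the continued fraction of $\alpha$. Its convergents lie alternately below and above $\alpha$, and by hypothesis the denominator following $m$ is $m^{1+o(1)}$. So there is a convergent $v/m$ with
\[ (\ln n)^{1/2}\leq m\leq(\ln n)^{1/2+o(1)},\qquad 0<\alpha-\frac vm<\frac1{m^2}\leq\frac1{\ln n}. \]
Any one graph with $v$ vertices and $m$ edges has a copy in $G(n,p)$ with probability at most $n^{v-\alpha m}\leq\exp(-(\ln n)^{1/2-o(1)})=o(1)$.

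\medskip
{\em Claim.} For large $n$, with probability at least $1/2$, $G(n,p)$ has some subgraph with $v$ vertices and $m$ edges.

\medskip
Given the Claim, list the isomorphism types of such graphs one at a time. Stop as soon as $G(n,p)$ contains a listed type with probability at least $1/2$. Containing a listed type is an increasing graph property of probability $1/2+o(1)$. It has width $m$ and so has influence at most $m$. This proves Theorem 3.

For the Claim we use the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}, in the following form. There is an absolute constant $K_0$ such that, if a random $m$-element set $F$ ($m\geq 2$) satisfies $\Pr[S\subseteq F]\leq\rho^{|S|}$ for all $S$ and $p\geq K_0\rho\ln m$, then a $p$-random set contains a possible value of $F$ with probability at least $1/2$.

Our $F$ is a cycle with evenly distributed chords, after the balanced graphs of Ruci\'nski and Vince \cite{RV}. Put $\beta=m/v>1$ and start with the cycle on $\mathbb{Z}_v$. Vertex $j$ {\em owns} $\lfloor j(\beta-1)\rfloor-\lfloor(j-1)(\beta-1)\rfloor$ chords. Their other ends form a uniformly random set of that size in $\{j+2,\ldots,j+\lfloor(v-1)/2\rfloor\}$, chosen independently for each $j$. No pair has two possible owners, so there are exactly $m$ edges. An arc of $t<v$ vertices contains $t-1$ cycle edges and owns fewer than $t(\beta-1)+1$ chords. Splitting a vertex set into maximal arcs, we see that any $t$ vertices span at most $\beta t$ edges. Let $F$ be the image of this graph under a uniformly random injection into $[n]$.

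Let $S$ have $s\geq 1$ edges covering $t\leq 2s$ vertices. We may assume $s/\beta\leq t\leq v$, as otherwise $S\subseteq F$ is impossible. The vertices of $S$ all lie in $F$ with probability at most $(v/n)^t\leq(v/n)^{s/\beta}$. Given this, their positions form a uniformly random injection into $\mathbb{Z}_v$. There are $2^s$ ways to choose which edges of $S$ are to be cycle edges. Fix one such choice, with $s_1$ edges. If these form disjoint paths, they all fall on the cycle with probability at most
\[ \frac{v^{t-s_1}2^{s_1}}{v(v-1)\cdots(v-t+1)}\leq 3^t(2/v)^{s_1}. \]
The only other possibility is that they form a cycle of length $v$. Ignoring one edge then gives the same bound multiplied by at most $v\leq 2^s$. Each vertex chooses at most $\beta$ chords from at least $v/3$ candidates. So, given the positions, the other edges of $S$ are all chords with probability at most $(3\beta/v)^{s-s_1}$. Altogether $\Pr[S\subseteq F]\leq\rho^s$ with
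\[ \rho=O_\alpha\left(n^{-v/m}\,v^{v/m-1}\right)=O_\alpha\left(p\,v^{\alpha-1}\right). \]
Since $v\sim\alpha m\rightarrow\infty$ and $\alpha<1$, we have $\rho\ln m=o(p)$, and the Claim follows.

\end{document}
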